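# Null controllability of planar heat equations with rough coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** In two space dimensions, we prove that the heat equation is null controllable as soon as its conductivity matrix has a logarithmic modulus of continuity in $L^1$. This includes all Hölder, BV and fractional Sobolev conductivities, with arbitrary contrast and anisotropy. The admissible control sets are exactly the thick sets on $\mathbb R^2$, and exactly the sets of positive measure in a bounded Lipschitz domain. In dimension three the result is false even for Hölder coefficients. The main tool is a quantitative unique continuation theorem for systems, one form of which holds for all bounded measurable conductivities.

## 1. Introduction

Let $\Omega$ be $\mathbb R^2$, or a bounded Lipschitz domain in $\mathbb R^2$ with Dirichlet or Neumann conditions. Consider
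$$a(x)\,\partial_t y-\operatorname{div}(A(x)\nabla y)+V(x)y=\mathbf 1_\omega v. \tag{1}$$
The coefficients are real and measurable, $A$ is symmetric, and
$$\Lambda^{-1}I\le A\le\Lambda I,\qquad \Lambda^{-1}\le a\le\Lambda,\qquad |V|\le\Lambda .$$
The equation is *null controllable in time $T$* if every $y(0)\in L^2$ can be steered to $y(T)=0$ by a control with $\|v\|_{L^2}\le C_T\|y(0)\|_{L^2}$. A measurable set $\omega\subset\mathbb R^2$ is *thick* if $\inf_x|\omega\cap B(x,R)|>0$ for some $R$.

### Previous results

For the Laplacian on the whole space, Egidi–Veselić [EV] and Wang–Wang–Zhang–Zhang [WWZZ] proved that null controllability is equivalent to thickness. In bounded domains, open control sets were treated in [LR, FI] and measurable ones in [AEWZ]. For heterogeneous media, the best results known to me are the following.

- **Lipschitz $A$, any dimension.** See [IY] for open sets, and Burq–Moyano [BM] and Le Balc'h–Martin [LBM] for measurable and thick sets. Recent work allows time-dependent [WZ] or unbounded [LBT] potentials, with constant or Lipschitz leading coefficients.
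- **Special discontinuities.** Piecewise regular coefficients may jump across a smooth interface [DOP, LRR], or be stratified [BDL].
- **Dimension one.** Bounded measurable coefficients suffice, by Alessandrini–Escauriaza [AE].
- **Dimension three.** Filonov [Fi] constructed a matrix $A\in\bigcap_{\alpha<1}C^\alpha$ with a compactly supported eigenfunction. Null controllability then fails even from the complement of a ball.

Dimension two is the remaining case. The Lebeau–Robbiano method adds a variable, and so leads to a three-dimensional elliptic equation, where unique continuation can fail. To my knowledge, the planar problem was open for $A\in C^\alpha$, for $A\in BV$, and for piecewise constant $A$ with general interfaces.

### New results

Define the mean modulus of continuity
$$\varpi(r)=\sup_x\ r^{-2}\iint_{y,z\in\Omega\cap B(x,1),\ |y-z|<r}|A(y)-A(z)|\,dy\,dz .$$
We use one of the following conditions, for $0<r\le\frac12$:
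$$\text{(L)}\quad \varpi(r)\le L|\log r|^{-p},\qquad\qquad \text{(P)}\quad \varpi(r)\le Lr^\alpha\ \text{ for some }\alpha\in(0,1).$$
Condition (P) implies (L) for every $p$. It holds if $A$ is locally uniformly in $C^\alpha$, $BV$ or $W^{\alpha,1}$. In a bounded domain it also holds for piecewise constant $A$ whose interfaces have upper Minkowski dimension less than $2$.

**Theorem 1.** *There is $p_0$, depending only on $\Lambda$ and the Lipschitz constant of $\Omega$, with the following property. Assume (L) with $p\ge p_0$, and let $T>0$.*

1. *If $\Omega=\mathbb R^2$, then (1) is null controllable in time $T$ if and only if $\omega$ is thick.*
2. *If $\Omega$ is bounded, then (1) is null controllable in time $T$ if and only if $|\omega|>0$.*

*Under (P), there are $C,\beta$ such that $C_T\le\exp(CT^{-\beta})$ for $T\le1$.*

Theorem 1 follows from a local result. Write $B_r=B(0,r)$.

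**Theorem 2.** *Let $A$ be symmetric and measurable on $B_8$, with $\Lambda^{-1}I\le A\le\Lambda I$. Let $U\in H^1\cap L^\infty(B_8;\mathbb R^m)$ satisfy*
$$|\operatorname{div}(A\nabla U)|\le\lambda|U|,\qquad m\le\lambda .$$
*Let $E\subset B_1$ with $|E|\ge\gamma>0$. Then, for $\lambda\ge\lambda_0$ and every $k\ge k(\lambda)$,*
$$\sup_{B_1}|U|\le e^{-k}\sup_{B_8}|U|+e^{Ck\log^2k}\sup_E|U|, \tag{2}$$
*where*
$$k(\lambda)=\begin{cases}\lambda(\log\lambda)^{32}&\text{with no assumption on }\varpi,\\ \lambda(\log\lambda)^{-5}&\text{under (L) with }p\ge p_0(\Lambda),\\ \lambda^{\theta},\quad \theta=\theta(\Lambda,\alpha)\in(\tfrac12,1)&\text{under (P).}\end{cases}$$
*The constants $C,\lambda_0$ depend only on $\Lambda$, $\gamma$ and the constants in (L) or (P). If $E$ contains a disc of radius $\gamma$, the factor $\log^2k$ can be omitted.*

Letting $k\to\infty$ shows that, for **every** bounded measurable elliptic $A$, a solution on a connected open set that vanishes on a set of positive measure vanishes identically. Unique continuation was known for real scalar equations; see [Al]. The extension to systems, and hence to complex potentials, appears to be new.

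I do not prove Theorem 1 for every bounded measurable $A$. The first case of Theorem 2 misses what is needed by a power of $\log\lambda$.

### Method

A single real solution can be turned into a solution of a Poisson equation by a quasiconformal map. The map depends on the solution, so this classical device of Bers and Nirenberg does not apply directly to systems.

We apply it to one random component $w=\langle U,g\rangle$. The effective potential $\lambda|U|/|w|$, suitably truncated, has mass $O(\lambda\log^2\lambda)$. A subharmonic weight whose Laplacian dominates this mass gives the first case of Theorem 2.

When $A$ has some regularity, the weighted modulus of $U$ satisfies a mean value inequality over many wavelengths. A small fraction of the mass then suffices, which gives $k(\lambda)=o(\lambda)$.

Several ingredients have precedents. Quasiconformal maps and a weighted maximum principle are combined in [LMNN]. Positive multipliers are used in [Al], weights adapted to a potential in [KT], and several weights to avoid critical points in [Bu]. Lemma 9 is a classical minimum modulus argument using a Pólya peak. The final iteration in time follows [LR, Mi].

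## 2. A random component and its coordinates

Throughout, $\lambda$ is large and $\ell=\log\lambda$. Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim$ depend only on $\Lambda$. The symbol $o(\cdot)$ refers to $\lambda\to\infty$. We identify $\mathbb R^2$ with $\mathbb C$ and write $\operatorname{avg}_D$ for a Lebesgue average. Fix a smooth radial cutoff $\chi$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$.

In this section $U\in H^1\cap L^\infty(B_2;\mathbb R^m)$, $m\le\lambda$, and $F=\operatorname{div}(A\nabla U)$ satisfies $|F|\lesssim\lambda|U|$.

**Lemma 3.** *Given a measurable set $S_0\subset B_2$, there is $g\in\mathbb R^m$ with $|g|\le\lambda$ such that $w=\langle U,g\rangle$ and $f=\langle F,g\rangle$ satisfy*
$$\int_{S}\frac{|U|}{|w|+e^{-\ell^2}|U|}\lesssim\ell^2|S|\quad\text{for }S=B_2\text{ and }S=S_0,\qquad \big|\{|f|>\ell|F|\}\big|\lesssim e^{-\ell^2/2}.$$
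*The quotient is taken to be $0$ where $U=0$.*

*Proof.* Let $g$ be a standard Gaussian vector, so that $\mathbb E|g|\le\sqrt\lambda$. A standard real Gaussian $\xi$ satisfies $\mathbb E(|\xi|+e^{-\ell^2})^{-1}\lesssim\ell^2$ and $\mathbb P(|\xi|>\ell)\le2e^{-\ell^2/2}$. Apply Fubini's theorem and Markov's inequality. ∎

Let $\mathbf n=\nabla w/|\nabla w|$, or a fixed unit vector where $\nabla w=0$, and set
$$\tilde A=A+\frac{1-\det A}{\langle A\mathbf n,\mathbf n\rangle}\,\mathbf n^\perp\otimes \mathbf n^\perp .$$
Then $\det\tilde A=1$ and $\tilde A\nabla w=A\nabla w$. Moreover, $\tilde A$ is uniformly elliptic and $|\tilde A-A|\lesssim|\det A-1|$.

By the measurable Riemann mapping theorem, there is a quasiconformal map $X$ of the unit disc $\mathbb D$ onto $B_2$ such that $X(0)=0$ and
$$J\,DX^{-1}(\tilde A\circ X)DX^{-T}=I,\qquad J=\det DX.$$
We keep the names $U,F,w,f$ for their compositions with $X$. Discs in the new variable are written $D(z,r)$, with $D_r=D(0,r)$. In $\mathbb D$ we have
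$$\Delta w=Jf,\qquad \operatorname{div}(\sigma\nabla U)=JF,\qquad |\sigma-I|\lesssim|\det A-1|\circ X, \tag{3}$$
with $\sigma$ uniformly elliptic.

The map $X$ extends to the plane by reflection. We use the following standard facts [AIM, Chapters 3 and 13]. The map $X$ is quasisymmetric, and $X$ and $X^{-1}$ are Hölder continuous on the two discs. In particular, $X^{-1}(B_1)\subset D_{r_1}$ for some $r_1=r_1(\Lambda)<1$. The Jacobian is an $A_\infty$ weight: there is $q_1\in(1,2)$ such that, for every disc or square $D$ and every measurable $S\subset D$,
$$(\operatorname{avg}_DJ^{q_1})^{1/q_1}\lesssim\operatorname{avg}_DJ,\qquad \Big(\frac{|S|}{|D|}\Big)^{C}\lesssim\frac{J(S)}{J(D)}\lesssim\Big(\frac{|S|}{|D|}\Big)^{c}. \tag{4}$$
Here $J(S)=\int_SJ$.

Let $\psi=\langle U,e\rangle$ for a unit vector $e\in\mathbb R^m$. Let $D$ have radius $R$, with $2D\subset\mathbb D$ and $\lambda J(2D)\lesssim1$. The estimates of De Giorgi [GT, Chapter 8] and Meyers [Me], together with (4), give for some $q_2>2$
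$$\operatorname{osc}_{\varrho D}\psi\lesssim\varrho^c\sup_{2D}|U|\quad(0<\varrho\le1),\qquad (\operatorname{avg}_D|\nabla\psi|^{q_2})^{1/q_2}\lesssim R^{-1}\sup_{2D}|U|. \tag{5}$$
The maximum principle, applied to every such $\psi$, gives
$$\sup_D|U|\le2\sup_{\partial D}|U|\qquad\text{if }\lambda J(D)\le c. \tag{6}$$

**Lemma 4.** *Let $\varphi$ be $\lambda^{C}$-Lipschitz on $D=D(z_0,\lambda^{-C})\subset\mathbb D$. Suppose $|U|e^\varphi$ attains its maximum $M>0$ over $D$ at $z_0$. Then $|w|e^\varphi\ge\lambda^{-C'}M$ on a subset of $D$ of measure at least $\lambda^{-C'}$, where $C'=C'(C,\Lambda)$.*

*Proof.* Apply (5) with $e=U(z_0)/|U(z_0)|$ on a smaller concentric disc. This gives a disc $D'$, whose radius is a fixed power of $\lambda^{-1}$, on which $|U|e^\varphi\gtrsim M$. By Lemma 3,
$$|w|+e^{-\ell^2}|U|\gtrsim\ell^{-2}J(D')|U|$$
on a subset of $D'$ carrying half of $J(D')$. Now use (4). ∎

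## 3. Measurable sets at a very small scale

**Lemma 5.** *There is $N=N(\Lambda)\ge1$ with the following property. Suppose $|F|\le\lambda^{-N}|U|$ in $B_2$, $m\le\lambda$, and $E\subset B_1$ has measure at least $\gamma$. Then, for $\lambda\ge\lambda_0(\Lambda,\gamma)$ and $\ell^2\le n\le\lambda^2$,*
$$\sup_{B_1}|U|\le e^{-n}\sup_{B_2}|U|+e^{C_\gamma n}\sup_E|U|.$$

*Proof.* In this proof constants may depend on $\gamma$, but exponents of $\lambda$ do not. By homogeneity we may assume $|U|\le1$ on $B_2$ and $|U|\le e^{-C'n}$ on $E$, with $C'$ large. We must show $|U|\le e^{-n}$ on $B_1$.

Put $E'=X^{-1}(E)$, so $|E'|\gtrsim1$. Let $G$ solve $-\Delta G=\mathbf 1_{E'}$ in $\mathbb D$ with zero boundary values. Set
$$\varphi=n\big(C_\gamma G+|z|^2/4-1\big),\qquad W=e^\varphi .$$
For suitable $C_\gamma$ and $r_2\in(r_1,1)$ we have $\varphi\ge2n$ on $D_{r_1}$ and $\varphi\le0$ outside $D_{r_2}$. Also $|\varphi|+|\nabla\varphi|\lesssim n$.

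For compactly supported $\psi\in H^1$, integration by parts gives $\frac12\int\Delta\varphi\,|\psi|^2W^2\le\int|\bar\partial\psi|^2W^2$. Hence
$$\|\psi W\|_2\lesssim\|W\bar\partial\psi\|_2+\|\psi W\|_{L^2(E')}. \tag{7}$$

Let $M=\sup_{\mathbb D}|U|W$, and let $\chi_0\in C_c^\infty(\mathbb D)$ be a cutoff equal to $1$ near $\overline{D_{r_2}}$. Caccioppoli's inequality bounds $\nabla w$ in $L^2(\operatorname{supp}\chi_0)$ by $C\lambda$. Testing $\Delta w=Jf$ with $\chi_0$ times the truncation of $w$ at the levels $\pm\lambda e^{-C'n}$ gives
$$\int_{E'}|\nabla w|^2\lesssim\lambda^2e^{-C'n}.$$
For large $C'$, both $wW$ and $W\nabla w$ therefore have norm $O(\lambda)$ in $L^2(E')$.

Put $Y=\frac{\chi(nz)}{\pi z}*\frac{\chi_0\Delta w}{4}$. Then $\bar\partial Y=\chi_0\Delta w/4+Y'$, where $Y'$ is the convolution of $\chi_0\Delta w$ with a kernel of size $O(n^2)$ supported in $D_{2/n}$. On discs of radius $2/n$, $W$ varies by a bounded factor. Young's inequality gives
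$$\|YW\|_2+\|Y'W\|_2\lesssim n^2\|W\Delta w\|_{q_1}\lesssim\lambda^{5-N}M.$$
Apply (7) first to $\chi_0\partial w-Y$ and then to $\chi_0w$. We obtain
$$\|\chi_0wW\|_2\lesssim\lambda^{5-N}M+\lambda .$$
If $M>1$, the maximum is attained in $D_{r_2}$. Lemma 4 then bounds the left side below by $\lambda^{-C}M$, with $C$ independent of $N$. For $N>C+5$ we get $M\lesssim\lambda^{C+1}$. In either case $M\le e^n$, so $|U|\le e^{-n}$ on $D_{r_1}$. ∎

## 4. The main estimate and the weight

**Proposition 6.** *Let $A$ and $U$ satisfy the hypotheses of Theorem 2 on $B_3$, and let $\lambda^{-N-1}\le r_0\le\frac12$. For large $\lambda$,*
$$\sup_{B_1}|U|\le e^{-ck}\sup_{B_2}|U|+e^{Ck\log^2r_0}\sup_{B_{r_0}}|U|.$$
*Here $k=\lambda\ell^{32}$ in general. Under (L) with $p\ge p_0$ one can take $k=\lambda\ell^{-q}$ for some $q\ge5$. Under (P) one can take $k=\lambda^\theta$ for some $\theta\in(\frac12,1)$.*

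We call the first case *general* and the other two *regular*. The proof occupies Sections 4–6.

Fix $r_1<r_2<r_3<1$. Take $r_*=cr_0^C$ with $r_*<\min(r_1/2,\,r_3-r_2)$ and $X(D_{2r_*})\subset B_{r_0}$. Put
$$\mathcal A=\{r_*\le|z|\le r_3\},\qquad \mathcal A'=\{2r_*\le|z|\le r_2\}.$$
Let $d\in[\lambda^{-1/8},2\lambda^{-1/8})$ be a power of $2$.

### 4.1. Preparations in the regular case

**Normalizing the determinant.** Put $\vartheta_0=(\det A)^{-1/4}$, and let $\vartheta\in H^1(B_2)$ minimize
$$\int_{B_2}|\vartheta-\vartheta_0|^2+\lambda^{-1}A\nabla\vartheta\cdot\nabla\vartheta .$$
Truncation shows $\Lambda^{-1/2}\le\vartheta\le\Lambda^{1/2}$, and the Euler–Lagrange equation gives $|\operatorname{div}(A\nabla\vartheta)|\lesssim\lambda$. Comparison with a mollification of $\vartheta_0$ at scale $\lambda^{-1/4}$ gives $\|\vartheta-\vartheta_0\|_2^2\lesssim\varpi(\lambda^{-1/4})+\lambda^{-1/2}$. Finally,
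$$\operatorname{div}\big(\vartheta^2A\nabla(U/\vartheta)\big)=\vartheta F-U\operatorname{div}(A\nabla\vartheta).$$
We may therefore replace $(A,U)$ by $(\vartheta^2A,U/\vartheta)$. This keeps $|F|\lesssim\lambda|U|$, leaves $A/\sqrt{\det A}$ unchanged, and achieves
$$\int_{B_2}|\det A-1|\lesssim\varpi(\lambda^{-1/4})^{1/2}+\lambda^{-1/4}. \tag{8}$$
Section 2 is applied after this replacement. The symbol $\varpi$ always refers to the original matrix.

**The Jacobian.** Let $\mathcal Q$ be the family of dyadic squares of side $d$ that meet $\overline{D_{r_3}}$, and put $J_Q=\operatorname{avg}_{3Q}J$. Define $J^\sharp=(J-C_0J_Q)_+$ on each $Q\in\mathcal Q$, and $J^\sharp=0$ elsewhere.

**Lemma 7.** *If $C_0$ is large, then for every choice of $g$,*
$$\int J^\sharp\lesssim\int_{B_2}|\det A-1|+\varpi(\lambda^{-c})+\lambda^{-c}.$$

*Proof.* Let $\mu$ and $\mu_A$ be the complex dilatations associated with $\tilde A$ and $A/\sqrt{\det A}$. Then $|\mu-\mu_A|\lesssim|\det A-1|$ and $\bar\partial X=-(\mu\circ X)\overline{\partial X}$.

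Choose $c$ with $\operatorname{diam}X(3Q)\lesssim\lambda^{-2c}$. Let $\mu_Q$ be the value, at some point of $X(Q)$, of the mollification of $\mu_A$ at scale $\lambda^{-c}$. The function $Y=X+\mu_Q\bar X$ satisfies $|\nabla Y|^2\approx J$ and
$$\int_{3Q}|\bar\partial Y|^2\lesssim e_Q:=\int_{X(3Q)}|\mu-\mu_Q|^2\lesssim J(3Q).$$
Let $Y_1$ be the Cauchy transform of $\mathbf 1_{3Q}\bar\partial Y$, so that $\|\nabla Y_1\|_2^2\lesssim e_Q$. Since $Y-Y_1$ is holomorphic in $3Q$, we have $\sup_Q|\nabla(Y-Y_1)|^2\lesssim J_Q$. Thus $\int_QJ^\sharp\lesssim e_Q$. Sum over $Q$, using the bounded overlap of the sets $X(3Q)$. ∎

**Parameters.** Put $c_0=q_1-1$. Let $C_1=C_1(\Lambda)$ be a large constant, fixed in Section 6. Set
$$P=\ell^{\max(C_1,\,10/c_0)}\ \text{ under (L)},\qquad P=\lambda^{c'}\ \text{ under (P)},$$
$$\delta=P^{-C_1},\qquad Z=P^4,\qquad k=\lambda P^{-c_0/2}.$$
Take $p_0$ large, respectively $c'\le\frac1{10}$ small. Then (8) and Lemma 7 give, for large $\lambda$,
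$$\ell^{C_1}\le P\le\lambda^{1/10},\qquad \int_{B_2}|\det A-1|\le\delta,\qquad\int J^\sharp\le\delta .$$

Let $S_0\subset B_2$ be the set where the Hardy–Littlewood maximal function of $\mathbf 1_{B_2}|\det A-1|$ exceeds $\delta^{1/2}$. It does not depend on $g$, and $|S_0|\lesssim\delta^{1/2}$. Choose $g$ by Lemma 3, and define the *good set* $\mathcal G=\mathbb D\setminus X^{-1}(S_0)$.

Call $Q\in\mathcal Q$ *dense* if $J_Q>P$. By (4), $\sum_{Q\text{ dense}}J(3Q)\lesssim P^{-c_0}$.

### 4.2. Construction of the weight

In the general case, choose $g$ by Lemma 3, take $\mathcal G=\emptyset$, $Z=\ell^2$ and $k=\lambda\ell^{32}$, and call no square dense. In both cases define measures on $\mathbb D$ by
$$\nu=\frac{\lambda|U|\,J\,dz}{|w|+e^{-\ell^2}|U|},\qquad \nu'=\begin{cases}\ell^4\nu&\text{(general)},\\ P^{-8}\nu+\ell^4\nu|_{\mathbb D\setminus\mathcal G}+\ell^4\lambda J^\sharp dz&\text{(regular)}.\end{cases}$$
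The mass of $\nu'$ is $O(\lambda\ell^6)$ in the general case and $O(\lambda\ell^6P^{-8})$ in the regular case.

Let $\varepsilon=\lambda^{-N_1}$, with $N_1=N_1(\Lambda)$ fixed in Lemma 9. Call a dyadic square *heavy* if its side lies in $[\varepsilon,d]$ and its $\nu'$-measure is at least $1$. There are $O(\ell\,\nu'(\mathbb D))$ heavy squares. Denote their centres by $z_j$ and their sides by $s_j$.

Form a list of points $\xi_i$ with masses $n_i$. It consists of each $z_j$, with mass $Z\ell^{20}$, and the centre of each dense square $Q$, with mass $\ell^{10}\lambda J(3Q)$. The total mass is $O(\lambda\ell^{29})$ in the general case and $O(\lambda\ell^{27}P^{-4}+\lambda\ell^{10}P^{-c_0})$ in the regular case. In both cases,
$$\textstyle\sum_i n_i=o(k/\ell^2). \tag{9}$$

Let $H_s$ be the radial function with $H_s(0)=0$ and $\Delta H_s=(|z|^2+s^2)^{-1}$. Its radial derivative is $\log(1+|z|^2/s^2)/(2|z|)$. Put $G_s(z)=\chi(z/d)(H_s(z)-H_s(d))$. For $\varepsilon\le s\le d$, $|z|\le3$ and $1\le i\le3$,
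$$|H_s|+|G_s|\lesssim\ell^2,\qquad|\nabla^iH_s|+|\nabla^iG_s|\lesssim\frac{\ell}{(|z|+s)^i},\qquad|\Delta G_s-\Delta H_s|\lesssim\frac{\ell}{|z|^2+d^2}. \tag{10}$$

Define a coarse and a fine weight by
$$\varphi_{\rm c}(z)=k\log^2|z|+\sum_in_iH_d(z-\xi_i),\qquad\varphi_{\rm f}(z)=\ell^{20}\sum_jG_{s_j}(z-z_j).$$
For complex $\eta$ with $|\eta|\le d$, put
$$\varphi_\eta(z)=\varphi_{\rm c}((1+\eta)z)+\varphi_{\rm f}(z),\qquad\Phi=\max_{|\eta|\le d}\varphi_\eta,\qquad M=\max_{\mathcal A}|U|e^\Phi .$$
The maximum over $\eta$ keeps us away from critical points of $\varphi_{\rm c}$. By (9) and (10), $\Phi$ is $\lambda^C$-Lipschitz on $\mathcal A$, and there
$$\Phi=k\log^2|z|+o(k). \tag{11}$$

The convexity of the weight is measured by
$$h_{\rm c}^2=\frac k{|z|^2}+\sum_i\frac{n_i}{|z-\xi_i|^2+d^2},\qquad h^2=h_{\rm c}^2+\sum_j\frac{\ell^{20}}{|z-z_j|^2+s_j^2}.$$
Each of the lengths $|z|$, $d$ and $|z-z_j|+s_j$ is at least $\ell^{10}/h(z)$. Also, $\Delta\varphi_{\rm f}=h^2-h_{\rm c}^2+O(\ell h_{\rm c}^2/Z)$ by (10). Hence, on $\mathcal A$,
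$$\Delta\varphi_\eta\approx h^2,\qquad|\nabla^2\varphi_\eta|\lesssim\ell h^2,\qquad|\nabla^3\varphi_\eta|\lesssim\ell^{-9}h^3, \tag{12}$$
and $h$ varies by a bounded factor on $D(z,\ell^4/h(z))$.

### 4.3. The weight near a point

Fix $x\in\mathcal A'$ and choose $\eta$ with $\varphi_\eta(x)=\Phi(x)$. From now on write
$$\varphi=\varphi_\eta,\qquad W=e^\varphi,\qquad u=|U|W,\qquad h=h(x),$$
$$r=\ell/h,\qquad\tau=|\nabla\varphi(x)|+\ell^6h,\qquad\mathcal Z=D(x,\ell^3r)\subset\mathcal A .$$
Then $u\le M$ on $\mathcal A$. By (12), $|\nabla\varphi-\nabla\varphi(x)|\lesssim\tau/\ell$ on $\mathcal Z$.

**Lemma 8.** *(a) If $h\le1/\varepsilon$, then $\nu'(\mathcal Z)\le9$. (b) In the regular case, $h\tau\ge\ell^{10}\lambda P$.*

*Proof.* (a) Cover $\mathcal Z$ by at most nine dyadic squares that meet it and have side in $[\ell^4/h,2\ell^4/h)\subset[\varepsilon,d]$. If one were heavy, the definition of $h$ would give $h^2\gtrsim\ell^{12}h^2$, which is false.

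(b) On $|\zeta|\le d$, the function $\zeta\mapsto\varphi_{\rm c}((1+\zeta)x)$ has Laplacian at least $4c|x|^2h_{\rm c}^2$, where $h_{\rm c}=h_{\rm c}(x)$. Its maximum point $\eta$ therefore lies on the boundary. After we subtract $c|x|^2h_{\rm c}^2(|\zeta|^2-d^2)$, the function is still subharmonic and still maximal at $\eta$. Taking the radial derivative gives
$$|\nabla\varphi_{\rm c}((1+\eta)x)|\gtrsim d|x|h_{\rm c}^2\ge dk .$$

Let $n$ be the number of $z_j$ in $D(x,2d)$. Then $Z\ell^{20}n\lesssim d^2h_{\rm c}^2$, so Cauchy–Schwarz gives
$$|\nabla\varphi_{\rm f}(x)|\lesssim\ell\,(\ell^{20}n)^{1/2}h\lesssim\ell\,Z^{-1/2}d\,h_{\rm c}h .$$
There are two possibilities. Either $|\nabla\varphi(x)|\gtrsim dk$, and then $h\tau\gtrsim dk^{3/2}\ge\lambda^{1.3}$. Or $|\nabla\varphi_{\rm f}(x)|\gtrsim d|x|h_{\rm c}^2$, and then
$$h\tau\ge h^2\gtrsim Z|x|^2h_{\rm c}^2/\ell^2\ge\lambda P^3/\ell^2.$$
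Both bounds imply the claim. ∎

**Lemma 9.** *If $N_1$ is large enough and $h>1/\varepsilon$, then $u(x)\le2e^{-c\ell^2}M$.*

*Proof.* Let $\mu=\frac1{2\pi}\mathbf 1_{\mathcal A}\Delta\varphi\,dz$. This is a positive measure of mass at most $\lambda^2$ and density at most $\lambda^C$. The function $\varphi-\int\log|\cdot-\zeta|\,d\mu(\zeta)$ is harmonic inside $\mathcal A$ and bounded by $\lambda^3$. Its gradient on $D(x,r_*/2)$ is therefore $O(\lambda^3/r_*)$.

Let $\Gamma\ge4$ be a large absolute constant, and define $\kappa$ by $\Gamma^\kappa=2$. Choose $R\ge r$ maximizing $R^{-\kappa}\mu(D(x,R))$, and put $\mu_R=\mu(D(x,R))$. Then
$$\mu_R\ge\mu(D(x,r))\gtrsim\ell^2,\qquad R\le\ell\varepsilon\lambda^{2/\kappa}.$$
Fix $N_1$ so large that $2\Gamma R\le r_*\lambda^{-4}$ and (6) applies to discs of radius at most $2\Gamma R$. For $|y-x|=s\in[\Gamma R,2\Gamma R]$ we then have
$$\varphi(y)-\varphi(x)\ge\int\log\Big|1-\frac{s}{|\zeta-x|}\Big|\,d\mu(\zeta)-1 .$$

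The mean of the integrand over $s\in[\Gamma R,2\Gamma R]$ is at least $\log(\Gamma-1)$ when $|\zeta-x|\le R$. It is always at least $-C\min(1,\Gamma R/|\zeta-x|)$, with $C$ absolute. By the choice of $R$, we have $\mu(D(x,2^i\Gamma R))\le2^{1+i/2}\mu_R$ for $i\ge0$. So the mean of the integral is at least $(\log(\Gamma-1)-C)\mu_R\ge\mu_R$.

Hence $\varphi\ge\varphi(x)+c\ell^2$ on one of these circles. On that circle $|U|\le Me^{-\varphi(x)-c\ell^2}$. Apply (6). ∎

## 5. Local estimates

We keep the notation of §4.3. Put $b=\ell^2/\tau$ if $|\nabla\varphi(x)|\ge\tau/2$, and $b=r$ otherwise. In both cases
$$b\le r,\qquad\ell^2\le b\tau\le2\ell^7 .$$
Up to logarithms, $b$ is the wavelength of the weight. Define $K(z)=\log(1+b/|z|)$.

**Lemma 10.** *Let $y\in\frac12\mathcal Z$, $b\le s\le r$ and $D=D(y,3s)$. For real $\psi\in W^{2,q_1}(D)$,*
$$|\psi|W(y)\lesssim\int_DK(z-y)|\Delta\psi|W\,dz+\ell^7e^{-ch^2s^2}\operatorname{avg}_D|\psi|W+e^{-c\ell^2}\sup_D|\psi|W .$$

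*Proof.* Let $z\in D(y,b)$. By (12) and Taylor's formula, there is a holomorphic quadratic polynomial $\Pi$ with $\operatorname{Re}\Pi(z)=\varphi(z)$ and
$$\operatorname{Re}\Pi(\zeta)\le\varphi(\zeta)-ch^2|\zeta-z|^2+C\qquad(|\zeta-z|\le r).$$
Apply the Cauchy–Pompeiu formula to $\chi(2(\cdot-z)/s)\,e^\Pi v$, where $v\in W^{1,q_1}$. If $z$ is a Lebesgue point of $v$, we get
$$|v|W(z)\lesssim\int_{D(z,s)}\frac{|\bar\partial v|W}{|\zeta-z|}\,d\zeta+e^{-ch^2s^2}\operatorname{avg}_{D(z,s)}|v|W. \tag{13}$$

On discs of radius $2/\tau$, $W$ varies by a bounded factor. The interior $L^1$ gradient estimate on such discs gives
$$\int_{D(z,s)}|\nabla\psi|W\lesssim\int_{D(z,2s)}\big(\tau|\psi|+\tau^{-1}|\Delta\psi|\big)W .$$
Take $v=\partial\psi$ in (13) and use $s\tau\ge1$. For almost every $z\in D(y,b)$ we obtain
$$|\nabla\psi|W(z)\lesssim\int_D\frac{|\Delta\psi|W}{|\zeta-z|}\,d\zeta+\tau e^{-ch^2s^2}\operatorname{avg}_D|\psi|W. \tag{14}$$

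Next we claim that
$$|\psi|W(y)\lesssim\int_{D(y,b)}\frac{|\nabla\psi|W}{|z-y|}\,dz+e^{-c\ell^2}\sup_D|\psi|W. \tag{15}$$
If $b=r$, this is (13) with $v=\psi$ and $z=y$. Otherwise, let $e$ be any unit vector within angle $\pi/4$ of $\nabla\varphi(x)$. Then $W(y+te)\ge e^{c\tau t}W(y)$ for $0\le t\le b$. Integrating $\partial_e\psi$ along this segment and averaging over $e$ gives (15).

Insert (14) in (15), and use $\int_{D(y,b)}|z-y|^{-1}|\zeta-z|^{-1}dz\lesssim K(\zeta-y)$. ∎

Note that $K(z)\lesssim\min(\ell^2,b/|z|)$ for $|z|\ge e^{-\ell^2}$. Also, $\int_{\mathbb D}K(z-y)^2J\,dz\lesssim1$ by (4). Therefore
$$\int_SK(z-y)J\,dz\lesssim J(S)^{1/2}\qquad(S\subset\mathbb D). \tag{16}$$

**Lemma 11.** *In the regular case, if $h\le1/\varepsilon$ and $y\in\frac12\mathcal Z$, then*
$$\lambda\int_{D(y,3r)}K(z-y)J\,dz\lesssim\ell^{-2}.$$
*In particular, $\lambda J(D(y,b))\lesssim1$.*

*Proof.* On each $Q\in\mathcal Q$ we have $J\le J^\sharp+C_0J_Q$. Lemma 8(a) gives $\lambda\int_{\mathcal Z}J^\sharp\lesssim\ell^{-4}$. Using (16) on $D(y,e^{-\ell^2})$ and $K\lesssim\ell^2$ elsewhere, we see that $J^\sharp$ contributes $O(\ell^{-2})$.

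Every $Q\in\mathcal Q$ that meets $\mathcal Z$ satisfies $\lambda J_Q\lesssim\ell^{-10}h\tau$. For dense $Q$ this follows from the definition of $h$, and otherwise from Lemma 8(b). Finally, $\int_{D_{3r}}K\lesssim br\lesssim\ell^8/(h\tau)$. ∎

The next lemma is the mean value inequality for the whole vector $U$.

**Lemma 12.** *Consider the regular case with $h\le1/\varepsilon$. Let $C_2\ge9$ and $s=\min(r,P^{C_2}b)$, and suppose $D(x,3s)$ meets $\mathcal G$. If $C_1$ is large in terms of $C_2$, then every $y\in D(x,\ell^3s/4)$ satisfies*
$$u(y)\le\frac{\ell^Ce^{-ch^2s^2}}{J(D(x,s))}\int_{\mathcal Z}uJ+\frac12\sup_{D(y,5s)}u .$$
*Here $c$ and $C$ do not depend on $C_1$ or $C_2$.*

*Proof.* Let $D'=D(x,\ell^3s)$. By quasisymmetry, $X(D')$ lies in a disc of comparable area centred at a point outside $S_0$. Hence (3) gives $\int_{D'}|\sigma-I|J\lesssim\delta^{1/2}J(D')$. By Chebyshev's inequality and (4), $\operatorname{avg}_{D'}|\sigma-I|\lesssim\delta^c$. Passing to a smaller disc costs a factor $\ell^6$, which we absorb by decreasing $c$:
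$$\operatorname{avg}_{D(y,4s)}|\sigma-I|\lesssim\delta^c .$$

We may assume $U(y)\ne0$. Put $e=U(y)/|U(y)|$, $\psi_0=\langle U,e\rangle$ and $\Sigma=\sup_{D(y,5s)}u$. By Lemma 11, estimate (5) applies on the discs of radius $1/\tau$ centred in $D(y,4s)$. Summing over a cover by such discs gives
$$\big(\operatorname{avg}_{D(y,4s)}|W\nabla\psi_0|^{q_2}\big)^{1/q_2}\lesssim\tau\Sigma .$$
Fix $q_3\in(2,q_2)$ and put $\mathbf R=\mathbf 1_{D(y,4s)}(\sigma-I)\nabla\psi_0$. Since $\sigma$ is bounded, Hölder's inequality gives
$$\big(\operatorname{avg}_{D(y,4s)}|W\mathbf R|^{q_3}\big)^{1/q_3}\lesssim\delta^c\tau\Sigma .$$

Let $Y$ be the decaying solution of $(\Delta-16\tau^2)Y=-\operatorname{div}\mathbf R$ in the plane. The gradient of the fundamental solution is $O(e^{-2\tau|z|}/|z|)$, and $|\nabla\varphi|\le2\tau$ on $\mathcal Z$. Since $q_3>2$, it follows that
$$|Y|W\lesssim\delta^cs\tau\,\Sigma\qquad\text{on }D(y,4s).$$
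On this disc, $\Delta(\psi_0-Y)=J\langle F,e\rangle-16\tau^2Y$. Apply Lemma 10 to $\psi_0-Y$ on $D=D(y,3s)$, and use Lemma 11:
$$u(y)\lesssim\ell^7e^{-ch^2s^2}\operatorname{avg}_Du+\big(\ell^{-2}+\delta^cs\tau(\ell^7+\tau^2bs)\big)\Sigma .$$
We have $s\tau\le2\ell^7P^{C_2}$ and $\delta=P^{-C_1}$. So the coefficient of $\Sigma$ is $o(1)$ when $C_1$ is large.

It remains to change the measure in the average. By (4), the subset of $D$ where $J\le\ell^{-C}\operatorname{avg}_DJ$ has measure at most $\ell^{-8}|D|$ for suitable $C$. Thus
$$\operatorname{avg}_Du\le\ell^{-8}\Sigma+\frac{\ell^C}{J(D)}\int_DuJ .$$
Finally, $J(D)\ge\ell^{-C}J(D')\ge\ell^{-C}J(D(x,s))$, again by (4). ∎

## 6. Proofs of Proposition 6 and Theorem 2

**Proof of Proposition 6.** We claim that
$$M\le e^{\ell^2}\sup_{\mathcal A\setminus\mathcal A'}|U|e^\Phi . \tag{17}$$
This implies the proposition. Indeed, by (11):

- $\Phi\ge k\log^2r_1-o(k)$ on $\mathcal A\cap D_{r_1}$;
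- $\Phi\le k\log^2r_2+o(k)$ on the outer part of $\mathcal A\setminus\mathcal A'$;
- $\Phi\lesssim k\log^2r_0$ on the inner part, which lies in $D_{2r_*}\subset X^{-1}(B_{r_0})$.

Suppose (17) fails. Then $M$ is attained in $\mathcal A'$, and Lemma 4 gives
$$S:=\max_{\mathcal A}|w|e^\Phi\ge\lambda^{-C}M .$$
Any quantity of size $\lambda^Ce^{-c\ell^2}M$ is therefore $o(S)$.

Let $S$ be attained at $x$. Since $|g|\le\lambda$, we have $|U|e^\Phi(x)\ge\lambda^{-C-1}M$. Thus $x\in\mathcal A'$, and we use the notation of §4.3 at this point. Lemma 9 shows that $h\le1/\varepsilon$.

By the definition of $\nu$,
$$\lambda uJ\,dz=\big(|w|+e^{-\ell^2}|U|\big)W\,d\nu\le2S\,d\nu\qquad\text{on }\mathcal Z .$$
Lemma 8(a) now yields
$$\lambda\int_{\mathcal Z\setminus\mathcal G}uJ\lesssim\ell^{-4}S,\qquad\text{and in the regular case}\qquad\lambda\int_{\mathcal Z}uJ\lesssim P^8S. \tag{18}$$

Apply Lemma 10 to $w$ with $y=x$ and $s=r$. Everywhere $|f|\lesssim\lambda^2|U|$. So, by (16) and Lemma 3, the disc $D(x,e^{-\ell^2})$ and the set $\{|f|>\ell|F|\}$ contribute $o(S)$. Hence
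$$S\lesssim\ell\lambda\int_{D(x,3r)}\min\Big(\ell^2,\frac b{|z-x|}\Big)\,uJ\,dz+o(S).$$
By (18), the part of the integral outside $\mathcal G$ contributes $O(S/\ell)$. In the general case $\mathcal G=\emptyset$, and we have a contradiction.

In the regular case, the part where $|z-x|\ge P^9b$ contributes $O(\ell S/P)=o(S)$, again by (18). Put $D_0=D(x,\min(3r,P^9b))$. What remains gives $\lambda\int_{D_0\cap\mathcal G}uJ\gtrsim\ell^{-3}S$. So there is $y_0\in D_0\cap\mathcal G$ with
$$\lambda J(D_0)\,u(y_0)\gtrsim\ell^{-3}S. \tag{19}$$

Let $s=\min(r,P^{C_2}b)$. Since $D_0\subset D(x,3s)$, Lemma 12 applies. Iterate it $\lfloor\ell^2\rfloor$ times starting at $y_0$. All the points involved stay in $D(x,\ell^3s/4)$, and we get
$$u(y_0)\lesssim\frac{\ell^Ce^{-ch^2s^2}}{J(D(x,s))}\int_{\mathcal Z}uJ+2^{-\ell^2}M .$$
Together with (18) and (19), this gives
$$1\lesssim\ell^CP^8e^{-ch^2s^2}\frac{J(D_0)}{J(D(x,s))}+o(1).$$
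If $s=r$, the quotient is bounded and the exponential equals $e^{-c\ell^2}$, so the right side is $o(1)$. If $s=P^{C_2}b$, the quotient is $O(P^{-c(C_2-9)})$ by (4). Fix $C_2$ so that this is $O(P^{-9})$. Then fix $C_1$ large enough for Lemma 12 and for $\ell^C/P=o(1)$. The right side is again $o(1)$. This contradiction proves (17). ∎

**Proof of Theorem 2.** Put $\varrho=\lambda^{-N}$. A covering argument gives $x_0\in E$ with $|E\cap B(x_0,\varrho)|\gtrsim\gamma\varrho^2$. Proposition 6, centred at $x_0$ and dilated by $2$, gives
$$\sup_{B_1}|U|\le e^{-ck}\sup_{B_8}|U|+e^{Ck\ell^2}\sup_{B(x_0,\varrho)}|U| ,$$
with $k$ as in that proposition. Since $\lambda\varrho^2\le\lambda^{-N}$, Lemma 5 applies on $B(x_0,2\varrho)$ after rescaling. Use it with $n=C'k\ell^2\le\lambda^2$ and $C'$ large. This proves (2) with $ck/2$ in place of $k$.

The hypotheses persist when $\lambda$ is increased, and this gives all larger values of $k$. If $E$ contains a disc of radius $\gamma$, apply Proposition 6 directly to that disc. ∎

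## 7. Proof of Theorem 1

In this section constants may depend on all the data. Let $H=a^{-1}(-\operatorname{div}A\nabla+V)$, which is self-adjoint on $L^2(a\,dx)$, and let $\|\cdot\|$ be the norm of this space. After multiplying solutions by an exponential in time, we may assume $V\ge0$. By duality, null controllability is equivalent to
$$\|e^{-TH}u_0\|\le C_T\|e^{-tH}u_0\|_{L^2((0,T)\times\omega)}\qquad\text{for all }u_0. \tag{20}$$
It suffices to consider real functions.

We first prove sufficiency. Put $\mathcal N(\lambda)=\lambda/\log^2\lambda$ under (L). Under (P), put $\mathcal N(\lambda)=\lambda^{\theta'}$ with $\theta<\theta'<1$. Let $n=\lceil\mathcal N(\lambda)\rceil$ and $k=k(C\lambda)$, so that $k\log^2k=o(n)$.

### Step 1: low frequencies

Let $f$ lie in the range of $\mathbf 1_{[0,\lambda]}(H)$. Set
$$f_j=\Big(\frac{H}{e\lambda}\Big)^jf,\qquad U_0=(f_0,\dots,f_{n-1}).$$
Then $\|f_j\|\le e^{-j}\|f\|$. We claim that, for large $\lambda$,
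$$\|f\|\le e^n\|U_0\|_{L^2(\omega)}. \tag{21}$$
On any region, append to $U_0$ a constant component equal to the supremum of $|f_n|$ over that region. The resulting vector $U$ satisfies $|\operatorname{div}(A\nabla U)|\le C\lambda|U|$ there.

*The plane.* After rescaling, every unit disc meets $\omega$ in measure at least $2\gamma$. Cover $\mathbb R^2$ by unit discs $B$ centred on a lattice. Apply Theorem 2 on $8B$ with
$$E=\big\{x\in\omega\cap B:\ |U_0(x)|\le\gamma^{-1/2}\|U_0\|_{L^2(\omega\cap B)}\big\},$$
which has measure at least $\gamma$. Local boundedness gives
$$\sup_{8B}|f_j|\lesssim\|f_j\|_{L^2(9B)}+\|Hf_j\|_{L^2(9B)}.$$
Squaring and summing over $B$, we get
$$\|f\|\lesssim\lambda e^{-k}\|f\|+e^{o(n)}\big(\|U_0\|_{L^2(\omega)}+\lambda e^{-n}\|f\|\big). \tag{22}$$
This proves (21).

*Bounded domains.* Near a boundary point write $\Omega=\{x_2>\phi(x_1)\}$. Use the standard flattening
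$$\Psi(y)=\big(y_1,\ Cy_2+\phi_{y_2}(y_1)\big),\qquad y_2>0,$$
where $\phi_t$ is the mollification of $\phi$ at scale $t$. For large $C$ this map is bi-Lipschitz, and $|D^2\Psi|\lesssim1/y_2$.

Pull back the equation and reflect it across $y_2=0$. Extend $U_0$ oddly in the Dirichlet case and evenly in the Neumann case, and keep the constant component unchanged. The ellipticity of the new matrix depends only on $\Lambda$ and $\|\phi'\|_\infty$. Its mean modulus is $O(\varpi(Cr)+r|\log r|)$. So Theorem 2 also applies near boundary points.

Take $\sup_\Omega|f_n|$ as the constant component. Cover $\overline\Omega$ by finitely many neighbourhoods $O_i$ on which Theorem 2 applies. Order them so that $|\omega\cap O_1|>0$ and each later one overlaps an earlier one. Choose $E\subset\omega\cap O_1$ as above. By induction on $i$, for every $k'\ge k$,
$$\sup_{O_i}|U|\le e^{-k'}\sup_\Omega|U|+e^{C_ik'\log^2k'}\sup_E|U| .$$
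For the inductive step, apply the disc case of Theorem 2 in the overlap with parameter $k'+1$, and then the inductive hypothesis with parameter $Ck'$. Since $\sup_\Omega|f_j|\lesssim\lambda\|f_j\|$, we again obtain (22), and hence (21).

### Step 2: powers of $H$ are time derivatives

Put $t_*=n/\lambda$. The $L^2(\omega)$-valued function $z\mapsto e^{-zH}f$ is entire, and its norm is $O(e^{2n}\|f\|)$ for $|z|\le2t_*$. On a closed subset of $[0,t_*]$ of measure at least $t_*/2$, its norm is at most
$$I=(2/t_*)^{1/2}\|e^{-tH}f\|_{L^2((0,t_*)\times\omega)}.$$
By the two-constants theorem, there is an absolute $\kappa\in(0,1)$ such that its norm on $|z|\le t_*$ is $O\big(I^\kappa(e^{2n}\|f\|)^{1-\kappa}\big)$.

For $j\le n$ we have $j!\,t_*^{-j}\le\lambda^j$. Cauchy's estimates therefore give the same bound for $\|U_0\|_{L^2(\omega)}$. With (21), we conclude that
$$\|f\|\le e^{Cn}\|e^{-tH}f\|_{L^2((0,t_*)\times\omega)}. \tag{23}$$

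### Step 3: iteration in time

Let $u(t)=e^{-tH}u_0$ and $T_\lambda=C_3\mathcal N(\lambda)/\lambda$. Apply (23) to $f=\mathbf 1_{[0,\lambda]}(H)u(T_\lambda/2)$. For $t\ge T_\lambda/2$, the high-frequency part of $u(t)$ has norm at most $e^{-\lambda T_\lambda/2}\|u_0\|$. Choosing first $C_4$ and then $C_3$ large gives
$$\|u(T_\lambda)\|\le e^{C_4\mathcal N(\lambda)}\|u\|_{L^2((0,T_\lambda)\times\omega)}+e^{-2C_4\mathcal N(\lambda)}\|u_0\| .$$

The series $\sum_jT_{2^j}$ converges. Put $t_j=\sum_{i\ge j}T_{2^i}$ and $\mathcal N_j=C_4\mathcal N(2^j)$, and note that $\mathcal N_{j+1}\le2\mathcal N_j$. Let $j_0$ be the first sufficiently large index with $t_{j_0}\le T$. For $j\ge j_0$, the last inequality on $[t_{j+1},t_j]$ gives
$$e^{-2\mathcal N_j}\|u(t_j)\|-e^{-2\mathcal N_{j+1}}\|u(t_{j+1})\|\le e^{-\mathcal N_j}\|u\|_{L^2((0,T)\times\omega)} .$$
Summing over $j\ge j_0$ proves (20) with $C_T\lesssim e^{2\mathcal N_{j_0}}$. Under (P) and for $T\le1$ we have $2^{j_0}\lesssim T^{-1/(1-\theta')}$. This gives the stated cost with $\beta=\theta'/(1-\theta')$.

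### Necessity

In a bounded domain, necessity is trivial. On $\mathbb R^2$ we follow [EV]. If $\omega$ is not thick, there are points $x_j$ with $|\omega\cap B(x_j,j)|\le1/j$. Let $u_j(t)=e^{-tH}\chi(\cdot-x_j)$.

The initial data have uniformly bounded Rayleigh quotients. Jensen's inequality for the spectral measure therefore gives $\|u_j(T)\|\ge c>0$.

The maximum principle gives $|u_j|\le1$. The weighted energy estimate gives $\int e^{2|x-x_j|}u_j(t)^2\,dx\le C$ for $t\le T$. Hence
$$\|u_j\|^2_{L^2((0,T)\times\omega)}\lesssim j^{-1}+e^{-2j}\longrightarrow0,$$
so (20) fails. ∎
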